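\documentclass[12pt,reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{{\mathord{\mathbb R}}}
\newcommand{\Z}{{\mathord{\mathbb Z}}}
\newcommand{\PP}{{\mathord{\mathbb P}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\ft}{\mathfrak t}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Self-trapping in the random displacement model]{Self-trapping and the breakdown of Lifshits tails in the random displacement model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\vspace{.3truein}
\centerline{\bf Abstract}

\medskip
{\sl We show that the Lifshits law fails for the random displacement model in every dimension $d\ge2$. For every attractive single-site potential and displacements uniformly distributed on a sufficiently large ball or cube, no periodic configuration attains the spectral minimum $E_0$. It is attained by a configuration with an exponentially localized ground state, and the integrated density of states satisfies $-\log N(E_0+\eps)\asymp|\log\eps|^{d+1}$. The same happens without overlap, for the uniform distribution on a cube and an open set of single-site potentials. For each $k=1,\ldots,d$ we also obtain non-overlapping models with reflection symmetric single-site potential for which $-\log N(E_0+\eps)\asymp\eps^{-(d-k)/2}|\log\eps|^{k}$.}

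\section{Introduction}

The subject of this paper is the random displacement model
\begin{equation}\label{eq:model}
H_\omega=-\Delta+V_\omega,\qquad V_\omega(x)=\sum_{n\in\Z^d}q(x-n-\omega_n),
\end{equation}
in $L^2(\R^d)$, $d\ge2$. The single-site potential $q$ is real, bounded and compactly supported. The displacements $\omega_n$ are independent, with a common distribution $\mu$ whose support $K$ is compact. We write $E_0$ for the minimum of the almost sure spectrum and $N$ for the integrated density of states (IDS).

Lifshits' argument predicts that $N(E_0+\eps)$ behaves like $\exp(-\eps^{-d/2})$, up to logarithmic factors in the exponent. A state of energy $E_0+\eps$ has to spread over a distance $\eps^{-1/2}$, and the medium has to be nearly optimal throughout this region. For Anderson models with sign-definite single-site potential this is a classical theorem, see \cite{KM}. The argument assumes that the optimal medium has an extended ground state. In a monotone model this is automatic, since the optimal couplings are all equal. The operator (\ref{eq:model}) is not monotone in $\omega$, and its optimal medium solves a nonlinear variational problem.

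Baker, Loss and Stolz \cite{BLS1} solved this problem under three hypotheses: $q$ is reflection symmetric, each displaced potential stays in its own unit cell, and $K$ contains the corners of the cube of permitted displacements. They found a periodic minimizer. In \cite{BLS2} they classified the periodic minimizers, and discovered that for $d=1$ their abundance produces a $1/\log^2$-singularity of the IDS. For $d\ge2$, under the same three hypotheses and some technical ones, Lifshits tail bounds were proven by Klopp and Nakamura \cite{KN2} and by Klopp, Loss, Nakamura and Stolz \cite{KLNS1}, who went on to establish localization. Lifshits tails are also known for small displacements in a periodic background \cite{GK}, and for positive $q$ with unbounded displacements \cite{Fu}.

It was asked in \cite[Section~5, (ii) and (iii)]{BLS2} whether the multi-dimensional model has Lifshits tails for general $\mu$, and what happens for bounded displacements which allow the potentials to overlap. The survey \cite[Section~2]{KLNS2} raises the question whether a periodic minimizer always exists, and expresses the belief that it does not.

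We show that there is a second low energy phase, in which there is no periodic minimizer and the Lifshits law is false. In the optimal configuration the whole lattice is displaced towards one center, where it binds the particle. We call this {\it self-trapping}, after the corresponding effect in polaron theory \cite{EH}. To come within $\eps$ of $E_0$, a random configuration then has to imitate the optimal one only up to a distance of order $|\log\eps|$.

No special choice of $q$ is needed for this. For {\it every} non-zero $q\le0$, if $\mu$ is uniform on a sufficiently large ball or cube, then
\begin{equation}\label{eq:intro1}
\exp\big(-C|\log\eps|^{d+1}\big)\le N(E_0+\eps)\le\exp\big(-c|\log\eps|^{d+1}\big).
\end{equation}
Thus a small smooth radial well, which has Lifshits tails by \cite{KLNS1} when it ranges over its own cell, loses them when the range is enlarged.

Overlap is not needed either. We prove (\ref{eq:intro1}) for the uniform distribution on the cube of permitted displacements and an open set of non-symmetric $q$. If instead $q$ is kept symmetric and the condition on the corners is dropped, then for each $k\in\{1,\ldots,d\}$ there are models in which the particle is trapped in exactly $k$ directions, and
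\begin{equation}\label{eq:intro2}
-\log N(E_0+\eps)\asymp\eps^{-(d-k)/2}|\log\eps|^k .
\end{equation}
Here $\asymp$ means that the ratio of the two sides stays between positive constants as $\eps\downarrow0$. These laws persist under small perturbations of $q$. In particular, none of the three hypotheses of \cite{BLS1} can be omitted.

Powers of $|\log\eps|$ are known to occur in constant magnetic fields \cite{KR}, and van Hove asymptotics occur in degenerate non-monotone models \cite{KN1,KN2}. We know of no earlier example of (\ref{eq:intro1}) or (\ref{eq:intro2}) at the bottom of the spectrum of a non-magnetic Schr\"odinger operator with bounded i.i.d.\ short-range disorder in dimension $d\ge2$.

Section~\ref{sec2} contains the statements on minimizing configurations, and Sections~\ref{sec3} and \ref{sec4} their proofs. The asymptotics of the IDS are derived in Section~\ref{sec5}. Section~\ref{sec6} lists what remains open.

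\section{Self-trapped configurations which minimize the ground state energy}\label{sec2}

A configuration is an element $\omega\in K^{\Z^d}$. Let $Q_\omega(f)=\int|\nabla f|^2+V_\omega f^2$, and let $E(\omega)$ be the bottom of the spectrum of $H_\omega$. Denote by $E_L$ the minimum of $E(\omega)$ over the $L$-periodic configurations, i.e.\ those invariant under $L\Z^d$. Then
\begin{equation}\label{eq:E0}
E_0=\inf_\omega E(\omega)=\lim_{L\to\infty}E_L .
\end{equation}
The first identity is standard, see \cite[Section~2]{KLNS2}. The second holds because a compactly supported test function involves only finitely many displacements. We call $\omega$ a {\it minimizer} if $E(\omega)=E_0$.

For periodic $\omega$, the number $E(\omega)$ is the lowest eigenvalue with periodic boundary conditions, and its eigenfunction is positive. Sums, integrals and norms of periodic objects are taken over one period unless a domain is indicated. The {\it cells} are the cubes $\Lambda_n=n+[-\frac12,\frac12)^d$.

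Our theorems should be compared with the following result.

\begin{proposition}[Theorem~1.1 in \cite{BLS1}]\label{prop:BLS}
Let $q$ be even in each variable and supported in $[-r,r]^d$, where $r<1/2$. Let $d_{max}=1/2-r$ and
\begin{equation}\label{eq:corners}
\{\pm d_{max}\}^d\subset K\subset[-d_{max},d_{max}]^d .
\end{equation}
Then $\omega_n=d_{max}((-1)^{n_1},\ldots,(-1)^{n_d})$ is a minimizer.
\end{proposition}

We say that a minimizer $\omega$ is {\it self-trapped in $k$ directions} if $H_\omega\psi=E_0\psi$ has a positive solution which decays exponentially in $x_1,\ldots,x_k$, and both $\omega$ and $\psi$ are invariant under integer translations in the other variables. For $k=d$ this makes $E_0$ an eigenvalue of $H_\omega$.

\begin{theorem}\label{thm:wells}
Let $q\le0$ be bounded, compactly supported and not almost everywhere zero. Let $G\subset\R^d$ be compact and convex, with $0$ in its interior. There is $D_0$ such that the following holds for $D\ge D_0$. If $K\subset DG$ and $K$ meets every closed ball of radius $d$ contained in $DG$, then no periodic configuration is a minimizer, and there is a minimizer which is self-trapped in $d$ directions.
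\end{theorem}

Examples are $K=DG$ and $K=\Z^d\cap DG$. In the second theorem every single-site potential stays in its own cell.

\begin{theorem}\label{thm:cells}
Let $d_{max}>0$ be sufficiently small and $r=1/2-d_{max}$.

(a) There is $q\in C_0^\infty((-r,r)^d)$ such that, for every $K$ satisfying (\ref{eq:corners}), no periodic configuration is a minimizer and there is a minimizer which is self-trapped in $d$ directions.

(b) For each $k\in\{1,\ldots,d\}$ there are $q\in C_0^\infty((-r,r)^d)$, even in each variable, and a set $K\subset[-d_{max},d_{max}]^d$ of $2^k$ points, such that no periodic configuration is a minimizer and there is a minimizer which is self-trapped in $k$ directions.

In both cases the conclusions remain true for all potentials supported in $[-r,r]^d$ which are sufficiently close to $q$ in $L^\infty$.
\end{theorem}

For $k=1$ the set in (b) consists of the two opposite corners $\pm d_{max}(1,\ldots,1)$.

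The two theorems share one difficulty. For a fixed potential, two distant traps are better than one, because tunneling lowers the energy. On the other hand, the sites between the traps cannot be displaced towards both. We have to show that this loss exceeds the gain from tunneling at every distance, although both are exponentially small.

\section{Proof of Theorem~\ref{thm:wells}}\label{sec3}

Write $w=-q$, $W=-V_\omega$ and $y_n=n+\omega_n$, and let $\supp w\subset B(0,r)$. We will fix a large length $\ell\ge d+r+1$, and then take $D$ large. In this section $c$ and $C$ denote positive constants which depend only on $d$, $q$ and $G$.

A ball of radius $2D$ contains at most $CD^d$ of the points $y_n$, so $W\le CD^d$. By the assumption on $K$, we can place $cD^d$ of these points in $B(0,d)$. A fixed test function which equals $1$ on $B(0,r+d)$ then gives $E_0\le C-cD^d$. Therefore
\[
\kappa^2:=-E_0\quad\mbox{satisfies}\quad cD^d\le\kappa^2\le CD^d .
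\]
The letter $\Gamma$ will stand for factors $e^{C\kappa}$, where $C$ may change from one occurrence to the next. Such factors absorb all powers of $D$.

Call a cell {\it heavy} if it contains $y_n$ for at least $\eta D^d$ indices $n$. We fix $\eta=\eta(d,q,G)>0$ so small that the sum $W_0$ of the wells $w(\cdot-y_n)$ centered outside the heavy cells always satisfies $W_0\le\kappa^2/4$. Join two heavy cells if their centers are at distance at most $10\ell$, and call the connected components {\it clusters}. A ball of radius $D$ meets at most $C$ heavy cells. Hence, for $D$ large compared with $\ell$, a cluster consists of at most $C$ cells.

Let $\omega$ be $L$-periodic with $E:=E(\omega)\le-\kappa^2/2$, and let $\psi>0$ be its normalized periodic ground state. There is at least one cluster, since otherwise $E\ge-\kappa^2/4$. Color the clusters $L$-periodically with the colors $1$ and $2$. Let $P_i$ be the union of the clusters of color $i$, and $W_i$ the sum of the wells centered in $P_i$. Define periodic functions $\psi_i\ge0$ by
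\begin{equation}\label{eq:split}
(-\Delta+M)\psi_i=W_i\psi,\qquad M:=-E-W_0\in[\kappa^2/4,\kappa^2].
\end{equation}
Then $\psi=\psi_1+\psi_2$, and $\psi_i>0$ if the color $i$ is used. We put $m=\min(\psi_1,\psi_2)$ and
\[
F(y)=\int_{\R^d}w(x-y)\psi(x)^2\,dx,\qquad F_i(y)=\int_{\R^d}w(x-y)\psi_i(x)^2\,dx .
\]

\begin{lemma}\label{lem:split}
If $\ell$ and then $D$ are chosen large enough, then for every such $\omega$ and every coloring
\begin{equation}\label{eq:repulsion}
\int m^2\le E(\omega)-E_L .
\end{equation}
Moreover, if $y_n$ has distance at least $2\ell$ from all heavy cells and $B(\omega_n,2\ell)\subset DG$, then $\max_{a\in K}F(n+a)\ge2F(y_n)$.
\end{lemma}

\begin{proof}
We start with local bounds. Harnack's inequality and the interior gradient estimate on balls of radius $1/\kappa$ give $|\nabla\psi|\le C\kappa\psi$. They also give $|\nabla\psi_i|\le C\kappa\psi_i$ at distance at least $r+1$ from $P_i$. Since $0\le\psi_i\le\psi$ and $|\Delta\psi_i|\le C\kappa^2\psi$, we have $|\nabla\psi_i|\le C\kappa\psi$ everywhere. By (\ref{eq:split}), $\psi_i\ge(-\Delta+\kappa^2)^{-1}W_i\psi$, and the kernel of this resolvent is at least $\Gamma^{-1}$ at bounded distances. Thus
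\begin{equation}\label{eq:near}
\psi\le\Gamma\psi_i\quad\mbox{within distance $r+2$ of $P_i$}.
\end{equation}
Together these facts show that, everywhere,
\begin{equation}\label{eq:harnack}
|\nabla\psi_i|\le\Gamma\psi_i,\qquad\psi_i(x)\le\Gamma\psi_i(x')\quad\mbox{for }|x-x'|\le1 .
\end{equation}
In particular $\Gamma^{-1}\psi_i^2\le F_i\le\Gamma\psi_i^2$.

The cost of splitting $\psi$ is given by the ground state representation. As $\psi_1\psi_2/\psi\le m$, we get from (\ref{eq:harnack}) that
\begin{equation}\label{eq:cost}
Q_\omega(\psi_i)-E\|\psi_i\|^2=\int\psi^2\Big|\nabla\frac{\psi_i}{\psi}\Big|^2
=\int\frac{|\psi_2\nabla\psi_1-\psi_1\nabla\psi_2|^2}{\psi^2}\le\Gamma\int m^2 .
\end{equation}
Now let $\omega^i$ be an $L$-periodic configuration in which $\omega^i_n$ maximizes $F_i(n+\cdot)$ over $K$. Passing from $\omega$ to $\omega^i$ lowers the sum of the two energies by $\sum_ng(n)$, where
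\[
g(n)=\sum_{i=1,2}\Big(\max_{a\in K}F_i(n+a)-F_i(y_n)\Big).
\]
Both terms are non-negative. We show that this gain is much larger than (\ref{eq:cost}).

If $\dist(x,P_i)\ge2\ell$, then $\Delta\psi_i\ge\kappa^2\psi_i/4$ in $B(x,\ell)$. Comparison with the function $y\mapsto\sum_j\cosh(\kappa(y_j-x_j)/2)$ shows that $\psi_i\ge e^{c\kappa\ell}\psi_i(x)$ at some point of this ball. If $B(x,2\ell)\subset n+DG$, then this point is within distance $d$ of $n+K$. Under these two conditions we therefore have
\begin{equation}\label{eq:growth}
\max_{a\in K}F_i(n+a)\ge\Gamma^{-1}e^{c\kappa\ell}\psi_i(x)^2 .
\end{equation}
Giving all clusters the same color and taking $x=y_n$, we obtain the last assertion of the lemma for large $\ell$.

We claim that for each $x\in\Z^d$ there is an index $n=n(x)$ with $|x-n|\le CD$ and
\begin{equation}\label{eq:gain}
\Gamma^{-1}e^{c\kappa\ell}m(x)^2\le g(n)+\Gamma m(y_n)^2 .
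\end{equation}
If $\dist(x,P_1\cup P_2)\ge2\ell$, take $n=x$ and apply (\ref{eq:growth}) with a color for which $\psi_i(y_n)=m(y_n)$.

Otherwise $x$ is within $2\ell$ of a heavy cell, say of color $1$, and then $\dist(x,P_2)\ge2\ell$. Among the at least $\eta D^d$ indices with $y_n$ in this cell, at most $C\ell D^{d-1}$ have $\dist(\omega_n,\partial(DG))\le5\ell$. Indeed, such $n$ lie in the $6\ell$-neighborhood of a fixed translate of $-\partial(DG)$. Choose one of the other indices. Then $B(x,2\ell)\subset B(y_n,5\ell)\subset n+DG$, so (\ref{eq:growth}) applies with $i=2$. By (\ref{eq:near}) we have $\psi_2(y_n)\le\Gamma m(y_n)$, and (\ref{eq:gain}) follows again.

Choose $n(x)-x$ to be $L$-periodic and sum (\ref{eq:gain}) over a period. Each index $n$, and each cell containing $y_{n(x)}$, is used at most $CD^d\le\Gamma$ times. In view of (\ref{eq:harnack}) we find
\[
\sum_ng(n)\ge\big(\Gamma^{-1}e^{c\kappa\ell}-\Gamma\big)\int m^2 .
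\]
None of the constants depends on $\ell$. For large $\ell$ we conclude with (\ref{eq:cost}) that
\[
(E_L-E)\big(\|\psi_1\|^2+\|\psi_2\|^2\big)\le\sum_{i=1,2}\big(Q_{\omega^i}(\psi_i)-E\|\psi_i\|^2\big)\le-\int m^2 .
\]
Since $\|\psi_1\|^2+\|\psi_2\|^2\le1$, this proves (\ref{eq:repulsion}).
\end{proof}

Theorem~\ref{thm:wells} now follows quickly. Suppose that an $L$-periodic $\omega$ is a minimizer, and regard it as $2L$-periodic. Clusters are bounded, so a cluster and its translate by $Le_1$ can be given different colors. Then $m>0$, while the right hand side of (\ref{eq:repulsion}) vanishes. This is a contradiction.

Next, for large $L$, take an $L$-periodic $\omega^{(L)}$ with energy $E_L$ and normalized ground state $\psi^{(L)}$. By (\ref{eq:repulsion}) it has exactly one cluster per period. After a lattice translation, $W\le\kappa^2/4$ on $[-L/2,L/2]^d\setminus B$, with a ball $B$ independent of $L$. Hence
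\[
-\kappa^2/2\ge E_L\ge-\kappa^2/4-\|W\|_\infty\int_B(\psi^{(L)})^2 ,
\]
and the mass in $B$ stays bounded away from zero. Along a subsequence, $\omega^{(L)}$ converges sitewise to some $\omega^*$, and $\psi^{(L)}$ converges locally to a positive $\psi^*\in L^2(\R^d)$ with $H_{\omega^*}\psi^*=E_0\psi^*$. Outside $B$ we have $V_{\omega^*}-E_0\ge3\kappa^2/4$, so $\psi^*$ decays exponentially. This completes the proof.

\section{Proof of Theorem~\ref{thm:cells}}\label{sec4}

We treat both parts together, with $k=d$ in case (a). We construct displacement models which are close to an explicitly solvable operator with $\delta$-interactions on the faces of the cells. The energy differences that matter are exponentially small, so ordinary perturbation theory does not transfer self-trapping from one to the other. Its place is taken by Lemmas~\ref{lem:ground} and \ref{lem:peierls}.

In this section $\kappa:=d$ and $\cS=\{\pm1\}^k\times\{0\}^{d-k}$. Let $T$ be the identity in case (a), and let
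\[
T\sigma=\Big(\sum_j3^j\sigma_j\Big)(1,\ldots,1)
\]
in case (b). In both cases $T$ is injective on $\cS-\cS$. Put $s_0=\max_{\cS}|T\sigma|_\infty$ and $h=d_{max}/s_0$, and write $\omega_n=hA_n$. In case (b) we take $K=hT\cS$. In case (a), $hT\cS$ is the set of corners.

A configuration is {\it discrete} if $A_n=T\sigma(n)$ with $\sigma(n)\in\cS$ for all $n$. For such a configuration let $b$ be the vector field equal to $\kappa\sigma(n)$ on $\Lambda_n$. Consider the face $F$ between $\Lambda_n$ and $\Lambda_{n+e_j}$, and let $\tau=\sigma(n+e_j)-\sigma(n)$. We call $F$ {\it plain} if $\tau=0$, a {\it ridge} if $\tau=-2e_j$, and a {\it defect} otherwise. The normal component of $b$ jumps by $\kappa\tau_j$ across $F$.

The interaction which we can generate on this face has strength $\alpha_F=\alpha_j(A_{n+e_j}-A_n)$, where
\begin{equation}\label{eq:alpha}
\alpha_j(p)=\sum_\xi w_\xi\big(\cos\theta_\xi-e^{-|\xi|p_j}\cos(\xi\cdot p-\theta_\xi)\big).
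\end{equation}
Here $\xi$ runs through finitely many non-zero vectors orthogonal to $e_j$, of different lengths, $w_\xi\ge0$ and $\theta_\xi\in\R$.

\begin{lemma}\label{lem:table}
There are functions $\alpha_j$ of the form (\ref{eq:alpha}) such that, in every discrete configuration, $\alpha_F=\kappa\tau_j$ on plain faces and ridges, and $\alpha_F>\kappa\tau_j$ on defects. In case (a), given $\eta>0$, we can also achieve $|\nabla\alpha_j-\kappa e_j|\le\eta$ on $[-2,2]^d$. In case (b) we can take all $\theta_\xi=0$ and all $\xi$ along a coordinate axis.
\end{lemma}

\begin{proof}
Note that $\alpha_j(0)=0$ always. In case (a) choose a unit vector $\nu\perp e_j$ such that $\lambda(p)=-p_j+i\nu\cdot p$ is injective on $\cS-\cS$. With $\xi=t\nu$, formula (\ref{eq:alpha}) produces all finite sums $\mathrm{Re}\sum_{t>0}z_t(1-e^{t\lambda(p)})$ with complex $z_t$. Exponentials with different exponents are linearly independent. Hence a fixed finite set of $t$ suffices to interpolate arbitrary values at the non-zero points of $\cS-\cS$. As $t\to0$, the function $\kappa t^{-1}\mathrm{Re}(1-e^{t\lambda(p)})$ tends to $\kappa p_j$ in $C^1([-2,2]^d)$. We take $t$ small and add a small interpolating correction.

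In case (b) take $\xi=te_i$ with a fixed $i\ne j$. The non-zero vectors $T\tau$ are of the form $v(1,\ldots,1)$, with $v$ in a finite subset of $\R\setminus\{0\}$. The attainable lists of values form the convex cone generated by the vectors $(1-e^{-tv}\cos tv)_v$, $t>0$.

Fix a negative value $v_0$ and a sign. We claim that some element of the cone has this sign at $v_0$ and is positive at all other $v$. If not, we can separate the cone from an open orthant. This gives a non-zero vector $(m_v)$, with $m_v\ge0$ for $v\ne v_0$, such that
\[
\sum_vm_v(1-e^{-tv}\cos tv)\le0\quad\mbox{for all }t>0 .
\]
If the smallest $v$ with $m_v\ne0$ is negative, the sum is unbounded from above. If it is positive, the sum is positive. Both are impossible, which proves the claim.

For $j\le k$ we use $v_0=-2\cdot3^j$, the value belonging to a ridge. A positive combination of the two elements just found equals $-2\kappa$ at $v_0$ and exceeds $2\kappa$ elsewhere. For $j>k$ there are no ridges, and we use an element which is positive everywhere.
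\end{proof}

We fix these functions. From now on $o(1)$ refers to $h\to0$ and is uniform in everything else, and constants do not depend on $h$. Let $S_n=n+(-1,1)^d$, and let the {\it block} $B_n$ be the union of the $3^d$ cells which meet $S_n$. For a smooth function $\varphi$ set
\begin{gather*}
a=e^{2\varphi},\qquad U=a\,(V_\omega-\Delta\varphi-|\nabla\varphi|^2),\\
\ft_{A,E}(f)=\int a|\nabla f|^2+(U-Ea)f^2 .
\end{gather*}
Integration by parts gives $\ft_{A,E}(f)=Q_\omega(e^\varphi f)-E\|e^\varphi f\|^2$.

The next lemma combines two known effects. A rapidly oscillating potential acts to second order as an attractive one, see e.g.\ \cite{DVW}, and a thin layer acts as a $\delta$-interaction, see e.g.\ \cite{BEHL}.

\begin{lemma}\label{lem:layers}
For small $h$ there is $q_h\in C_0^\infty((-r,r)^d)$, even in each variable in case (b), with the following property. Let $q$ be supported in $[-r,r]^d$ with $\|q-q_h\|_\infty\le h$. Then for each configuration there is $\varphi=\sum_F\varphi_F$ with $\|\varphi\|_\infty=o(1)$, such that (i)--(iv) hold.
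\begin{itemize}
\item[(i)] $\varphi_F$ is supported in the two cells adjacent to $F$, within distance $h^{1/2}$ of $F$. Up to translation it depends only on the direction of $F$ and on the displacements in these two cells.
\item[(ii)] $U=Y_0+\mathrm{div}\,Y$ with $|Y_0|+|Y|\le C$.
\item[(iii)] For $f,g\in H^1(S_n)$,
\[
\Big|\int_{S_n}Ufg-\sum_F\alpha_F\int_{F\cap S_n}fg\Big|\le o(1)\|f\|_{H^1(S_n)}\|g\|_{H^1(S_n)} .
\]
\item[(iv)] For $A$, $\tilde A$ and $f$ with a common period, and $E$ in a bounded set,
\begin{multline*}
\Big|\ft_{A,E}(f)-\ft_{\tilde A,E}(f)-\sum_F(\alpha_F-\tilde\alpha_F)\int_Ff^2\Big|\\
\le o(1)\sum_n|A_n-\tilde A_n|\,\|f\|^2_{H^1(B_n)} .
\end{multline*}
\end{itemize}
\end{lemma}

\begin{proof}
The potential $q_h$ is a sum of $d$ terms, one for each direction $j$. Fix a non-zero $\varrho\ge0$ in $C_0^\infty((s_0,s_0+1))$. Let $0\le\zeta\le1$ be a smooth function of the variables $x_i$, $i\ne j$, and even in each of them. We require $\zeta=1$ if all $|x_i|\le\frac12-2h^{1/4}$, $\zeta=0$ if some $|x_i|\ge\frac12-h^{1/4}$, and that derivatives of order $l$ are $O(h^{-l/4})$. The $j$-th term of $q_h$ is
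\[
\sum_\pm\varrho\Big(\frac{1/2\mp x_j}{h}\Big)\Big[h^{-3/2}\zeta\sum_\xi c_\xi\cos\Big(\frac{\xi\cdot x}{h}+\theta^\pm_\xi\Big)+h^{-1}\lambda\zeta^2\Big],
\]
where $\theta_\xi^+=0$ and $\theta^-_\xi=\theta_\xi$. The constants $c_\xi$ and $\lambda$ are chosen below. The support and the symmetry are as stated.

Put the origin at the center of a face $F$ normal to $e_j$, and write $X=x/h$. Let $hA^-$ and $hA^+$ be the displacements to the left and to the right of $F$. The two oscillating layers next to $F$ have the profiles $P_\pm(X-A^\pm)$, where
\[
P_-(X)=\varrho(-X_j)\sum_\xi c_\xi\cos(\xi\cdot X),\qquad
P_+(X)=\varrho(X_j)\sum_\xi c_\xi\cos(\xi\cdot X+\theta_\xi).
\]
They lie on opposite sides of $F$. Solve $\Delta\Phi_\pm=P_\pm$ by convolving each mode in the variable $X_j$ with $-e^{-|\xi||X_j|}/(2|\xi|)$. With a cutoff $\zeta_0\in C_0^\infty((-1,1))$ which equals $1$ near $0$, define
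\[
\varphi_F(x)=h^{1/2}\zeta_0(x_j/h^{1/2})\sum_\pm\zeta(x-hA^\pm)\,\Phi_\pm(X-A^\pm).
\]
Then (i) holds, and different $\varphi_F$ have disjoint supports. The terms of order $h^{-3/2}$ in $V_\omega-\Delta\varphi$ cancel. We are left with $U=U_0+\sum_FU_F$, where $U_0=O(h)$ comes from $q-q_h$, and $U_F$ is supported as in (i). With $\Phi=\sum_\pm\Phi_\pm(X-A^\pm)$,
\begin{equation}\label{eq:UF}
U_F=h^{-1}\zeta^2\Big(\lambda\sum_\pm\varrho(\pm(X_j-A^\pm_j))-|\nabla_X\Phi|^2\Big)+O\big(h^{-3/4}e^{-c|X_j|}\big).
\end{equation}
A primitive of $U_F$ in $x_j$ is bounded. Cutting it off at distance $1/4$ from $F$ gives (ii).

Integrate the bracket in (\ref{eq:UF}) over $X_j$. The result is a trigonometric polynomial in the remaining variables. In its mean value only the cross term depends on $A^\pm$. Since $-2\int\nabla\Phi_-\cdot\nabla\Phi_+=2\int P_-\Phi_+$ in the mean, this term equals
\[
-\sum_\xi\frac{c_\xi^2}{2|\xi|}\Big(\int\varrho(s)e^{-|\xi|s}\,ds\Big)^2e^{-|\xi|p_j}\cos(\xi\cdot p-\theta_\xi),\qquad p=A^+-A^- .
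\]
Choose $c_\xi$ so that the coefficients are the $w_\xi$, and choose $\lambda$ so that the mean value vanishes for $p=0$. The mean value is then $\alpha_j(p)$. Thus $\int U_F\,dx_j$ is bounded and tends to $\alpha_F$ in the weak-$*$ sense in $L^\infty(F)$, uniformly in $A^\pm$.

Let $f,g$ lie in the unit ball of $H^1(S_n)$. Replacing them in $\int U_Ffg$ by their traces on $F$ causes an error $O(h^{1/4})$. The trace map into $L^2$ is compact, so the products of the traces form a precompact subset of $L^1(F\cap S_n)$. On this set the weak-$*$ convergence is uniform, which proves (iii).

For (iv) we differentiate along the segment from $\tilde A$ to $A$. The derivatives of $a$ with respect to $A^\pm$ are $O(h^{1/2})$. Formula (\ref{eq:UF}) can be differentiated with the same error bound, so the preceding argument applies to the derivatives of $U_F$ and $\alpha_F$. In the term containing $U_0$, we move the translation of $q-q_h$ onto $af^2$. As $|\nabla a|\le Ch^{-1/2}$, this term has Lipschitz constant $O(h^{3/2})$.
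\end{proof}

Let $q$ be as in Lemma~\ref{lem:layers}. A discrete configuration is {\it perfect} if, for some $z\in(\Z+\frac12)^k$,
\[
\sigma_j(n)=\mathrm{sgn}(z_j-n_j),\qquad j=1,\ldots,k .
\]
The perfect configurations are translates of each other and have no defects. Their limiting operator is $-\Delta-2\kappa\sum_{j\le k}\delta(x_j-z_j)$. On the cylinder $\R^k\times(\R/\Z)^{d-k}$ it has the isolated lowest eigenvalue $-k\kappa^2$, with eigenfunction
\[
u_0(x)=\exp\Big(-\kappa\sum_{j\le k}|x_j-z_j|\Big),\qquad\nabla\log u_0=b .
\]
By (iii) and the min-max principle, the operator $H_\omega$ of a perfect configuration also has an isolated lowest eigenvalue $E_*=-k\kappa^2+o(1)$ on the cylinder. We write its positive eigenfunction as $e^\varphi u$. This is a bounded positive solution on $\R^d$, so $E(\omega)=E_*$. We need to compare $u$ with $u_0$ also in the region where both are exponentially small.

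\begin{lemma}\label{lem:ground}
For small $h$ the function $u$ decays exponentially in $x_1,\ldots,x_k$. Moreover, $\beta=\nabla\log u$ satisfies, uniformly in $n$,
\begin{equation}\label{eq:multiplier}
\|(\beta-b)f\|_{L^2(\Lambda_n)}\le o(1)\|f\|_{H^1(\Lambda_n)} .
\end{equation}
\end{lemma}

\begin{proof}
Shift the coordinates so that $z=0$. By (ii), the equation for $u$ has uniformly bounded coefficients in divergence form. Thus Harnack's inequality and the local H\"older and $H^1$ estimates hold uniformly in $h$, see \cite[Chapter~8]{GT}. Consider a sequence $h\to0$ and integer vectors $m=m(h)$. After a bounded change of $m$ and passage to a subsequence, there is $J\subset\{1,\ldots,k\}$ such that $m_j=0$ for $j\in J$ and $m_j\to\pm\infty$ for the other $j\le k$. By (iii), a further subsequence of $u(\cdot+m)/u(m)$ converges locally uniformly to a positive solution of
\begin{equation}\label{eq:limit}
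(L_J+k\kappa^2)v=0,\qquad L_J=-\Delta-2\kappa\sum_{j\in J}\delta(x_j).
\end{equation}
We call such $v$ a {\it limit}. The main task is to show that the limits are those of $u_0$. We will use the strong maximum principle for these operators: a non-negative continuous supersolution with a zero vanishes identically \cite[Theorem~8.18]{GT}.

\smallskip
{\it Step 1: decay away from a ridge.} Fix $j\le k$, write $x=(s,y)$ with $s=x_j$, and let $L'$ be the part of $L_J$ acting on $y$. Let $\vartheta\ge0$ be the Dirichlet ground state of $-\partial_s^2-2\kappa\delta(s)$ on an interval so long that its eigenvalue is below $-\kappa^2/2$. Extended by zero, it satisfies $(-\partial_s^2-2\kappa\delta)\vartheta\le-\kappa^2\vartheta/2$ on $\R$. Put $\bar v(y)=\int v(s,y)\vartheta(s)\,ds$. Every positive solution of (\ref{eq:limit}) with $j\in J$ then obeys
\begin{equation}\label{eq:super}
\big(L'+(k-\tfrac12)\kappa^2\big)\bar v\ge0 .
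\end{equation}
Choose $\kappa'>\kappa$ with $(k-1)\kappa'^2\le(k-\frac12)\kappa^2$. The bounded function
\[
\Psi(y)=\prod_{i\le k,\ i\ne j}\Big(1+\frac{\kappa}{\kappa'-\kappa}e^{-\kappa'|y_i|}\Big)
\]
also satisfies (\ref{eq:super}), as do the limits of its translates with the corresponding $J$.

We claim that, for all small $h$,
\begin{equation}\label{eq:outgoing}
u(s,y)\le Ce^{-\kappa|s|/2}\,\bar u(y).
\end{equation}
Otherwise there are $h\to0$ and $t=t(h)>0$ such that
\[
M=\max\frac{u}{e^{-\kappa|s|/2}\bar u+t\Psi}\to\infty .
\]
The maximum exists because $u$ vanishes at infinity on the cylinder. By Harnack's inequality, $|s|\to\infty$ at the maximum points. Translate these points into a bounded set, and divide by the value of $u$ there. Along a subsequence, $u$ tends to a solution $v>0$ of (\ref{eq:limit}) with $j\notin J$. The function $M(e^{-\kappa|s|/2}\bar u+t\Psi)$ tends to $\tilde v=e^{\pm\kappa s/2}v_1(y)+v_2(y)$, where $v_1,v_2\ge0$ satisfy (\ref{eq:super}). Hence $(L_J+k\kappa^2)\tilde v\ge\kappa^2\tilde v/4$. But $\tilde v\ge v$ with equality at one point, contrary to the strong maximum principle.

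\smallskip
{\it Step 2: limits at a ridge.} Let $v$ be a limit with $j\in J$. It inherits (\ref{eq:outgoing}). Let $\phi$ be a bounded real solution of $(-\partial_s^2-2\kappa\delta)\phi=\lambda\phi$ with $\lambda>0$. Then $v_\phi(y)=\int v(s,y)\phi(s)\,ds$ satisfies
\[
(L'+k\kappa^2+\lambda)v_\phi=0,\qquad|v_\phi|\le C\bar v .
\]
Suppose that $\Theta=\sup v_\phi/\bar v>0$. The class of positive solutions of (\ref{eq:limit}) with $j\in J$ which obey (\ref{eq:outgoing}) is closed under normalized limits of integer translations in $y$. So we may assume that the supremum is attained. By (\ref{eq:super}), $\Theta\bar v-v_\phi$ is then a non-negative strict supersolution with a zero, which is impossible. Applying this to $\pm\phi$ gives $v_\phi=0$. Thus $v(\cdot,y)\in L^1\cap L^2$ has no component in the continuous spectrum of $-\partial_s^2-2\kappa\delta$, and
\begin{equation}\label{eq:profile}
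v(s,y)=e^{-\kappa|s|}v(0,y).
\end{equation}

\smallskip
{\it Step 3: all limits.} It follows from (\ref{eq:profile}) that
\begin{equation}\label{eq:ratio}
u(x+e_j)/u(x)=e^{-\kappa}+o(1)
\end{equation}
uniformly on the hyperplane $s=1/2$. By (i), the coefficients $a$ and $U$ are invariant under $x\mapsto x+e_j$ in the half-space $s>1/2$. So for each constant $\Theta$, the function $u(\cdot+e_j)-\Theta u$ is an $H^1$ solution on this half of the cylinder. Suppose it is non-positive on the boundary. Its positive part, extended by zero, is then either zero or a minimizer of the Rayleigh quotient on the cylinder. It is not a positive multiple of $u$, so it is zero. The same applies to the negative part. Hence (\ref{eq:ratio}) holds uniformly for $s\ge1/2$, and its mirror image holds for $s\le-1/2$. This gives the exponential decay.

Now let $v$ be any limit, and $v_0$ the corresponding limit of $u_0$. By (\ref{eq:profile}) and (\ref{eq:ratio}), $v/v_0$ is independent of $x_j$ for $j\in J$ and periodic in all other variables. It attains its maximum and is therefore constant. We conclude that the oscillation of $\log(u/u_0)$ on $S_n$ is $o(1)$, uniformly in $n$.

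\smallskip
{\it Step 4: proof of (\ref{eq:multiplier}).} Subtract a constant from $\log(u/u_0)$ to get a function $\rho=o(1)$ on $S_n$, with $\nabla\rho=\beta-b$. Let $g\in C_0^\infty(S_n)$. Test the equation for $u$ with $\rho g^2/u$ and the equation for $u_0$ with $\rho g^2/u_0$, and subtract. This gives
\begin{multline*}
\int(a\beta-b)\cdot\nabla(\rho g^2)=\int\big(a|\beta|^2-|b|^2+E_*a+k\kappa^2\big)\rho g^2\\
-\Big(\int U\rho g^2-\sum_F\alpha_F\int_F\rho g^2\Big).
\end{multline*}
Put $I=\|g\nabla\rho\|^2$. The left hand side is $I+o(1)(I+\|g\|_{H^1}^2)$. The right hand side is $o(1)(I+\|g\|_{H^1}^2)$, where we apply (iii) to $\rho g$ and $g$. Thus $I\le o(1)\|g\|^2_{H^1}$. A bounded extension operator $H^1(\Lambda_n)\to H^1_0(S_n)$ yields (\ref{eq:multiplier}).
\end{proof}

We next divide a discrete configuration into pieces of perfect configurations and a remainder, in the spirit of a Peierls argument. Call $n$ {\it clean} if no face between two cells of $B_n$ is a defect. Call $n$ {\it regular} if the following holds for every $j\le k$: walking from $n$ in the direction $\sigma_j(n)e_j$ one reaches a ridge, and all sites visited before crossing it, including $n$, are clean. All other sites are {\it irregular}.

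Let $n$ be regular, and let $z_j$ be the coordinate of the first ridge on the $j$-th walk. The blocks along this walk fill a box without defects. In such a box $\sigma_j(m)$ depends only on $m_j$ and is non-increasing, so it equals $\mathrm{sgn}(z_j-m_j)$. This has two consequences. First, the configuration agrees on $B_n$ with the perfect configuration centered at $z$. Second, every regular $n'$ with $|n-n'|_\infty\le1$ leads to the same $z$.

For regular $n$ let $\beta_n$ be the field $\beta$ of this perfect configuration. For irregular $n$ let $\beta_n=b$. With the partition of unity $\chi_n(x)=\prod_i(1-|x_i-n_i|)_+$, define
\[
\cE=\sum_{n\in\Z^d}\chi_n|\nabla f-\beta_nf|^2,\qquad Z=\sum_{F\ \mathrm{defect}}\int_Ff^2 .
\]

\begin{lemma}\label{lem:peierls}
For small $h$, every periodic discrete configuration and every $f\in H^1_{loc}$ with the same period satisfy
\begin{gather}
X:=\sum_{n\ \mathrm{irregular}}\|f\|^2_{H^1(B_n)}\le C\Big(\int\cE+Z\Big),\label{eq:hardy}\\
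\ft_{A,E_*}(f)\ge(1-o(1))\int\cE+cZ .\label{eq:peierls}
\end{gather}
\end{lemma}

\begin{proof}
Write $\|\cdot\|_n$ for the norm of $L^2(\Lambda_n)$. By convexity and (\ref{eq:multiplier}),
\begin{equation}\label{eq:excess}
\|\nabla f-bf\|_n\le\Big(\int_{\Lambda_n}\cE\Big)^{1/2}+o(1)\|f\|_{H^1(\Lambda_n)} .
\end{equation}
Integrating $\partial_jf-b_jf$ along lines parallel to the axes, we can pass from a cell or a face to an adjacent cell. Together with (\ref{eq:excess}) this gives
\begin{equation}\label{eq:block}
\|f\|^2_{H^1(B_n)}\le C\|f\|_n^2+C\int_{B_n}\cE ,
\end{equation}
with $C$ depending only on $d$. The same bound holds with $\|f\|^2_n$ replaced by $\int_Ff^2$, for any face $F$ inside $B_n$. Hence the sites which are not clean contribute at most $C(\int\cE+Z)$ to $X$.

Let $n$ be clean but irregular. Choose a direction $j$ in which regularity fails, and let $n'=n+\sigma_j(n)e_j$. The face between $n$ and $n'$ is neither a defect nor a ridge, so $\sigma(n')=\sigma(n)$, and $n'$ is again irregular. On both cells the component of $b$ in the direction $n'-n$ equals $\kappa$. Integration in this direction gives
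\[
\|f\|_n^2\le2e^{-2\kappa}\|f\|_{n'}^2+C\|\nabla f-bf\|^2_{L^2(B_n)} .
\]
Each $n'$ arises from at most $d$ sites $n$, and $2de^{-2\kappa}\le1/2$. Summing and using (\ref{eq:excess}), we find
\[
\sum_{n\ \mathrm{irregular}}\|f\|_n^2\le C\Big(\int\cE+Z\Big)+o(1)X .
\]
With (\ref{eq:block}) this proves (\ref{eq:hardy}).

Now write $\ft_{A,E_*}(f)=\sum_n\ft_n$, where $\ft_n=\int_{S_n}\chi_n\big(a|\nabla f|^2+(U-E_*a)f^2\big)$. If $n$ is regular, then $a$ and $U$ agree on $S_n$ with the coefficients of a perfect configuration. Testing its equation with $\chi_nf^2/u$ gives the exact identity
\[
\ft_n=\int_{S_n}\chi_na|\nabla f-\beta_nf|^2-\int_{S_n}f^2\,\nabla\chi_n\cdot a\beta_n .
\]
If $n$ is irregular, we use (iii), the identity $|b|^2=k\kappa^2$ and an integration by parts. Up to an error $o(1)\|f\|^2_{H^1(S_n)}$,
\[
\ft_n=\int_{S_n}\chi_n|\nabla f-bf|^2-\int_{S_n}f^2\,\nabla\chi_n\cdot b+\sum_F(\alpha_F-\kappa\tau_j)\int_F\chi_nf^2 .
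\]
The sites adjacent to a defect are irregular. By Lemma~\ref{lem:table}, the face terms therefore add up to at least $cZ$. Since $\sum_n\nabla\chi_n=0$, we obtain
\[
\ft_{A,E_*}(f)\ge(1-o(1))\int\cE+cZ-o(1)X-\int f^2\sum_{n\ \mathrm{regular}}\nabla\chi_n\cdot(a\beta_n-b).
\]
Consider a point $x$ outside the blocks of the irregular sites. All $n$ with $x\in S_n$ are regular and have the same $\beta_n$, so the last integrand vanishes for almost every such $x$. Its integral over the remaining set is $o(1)X$ by (\ref{eq:multiplier}). Now (\ref{eq:peierls}) follows from (\ref{eq:hardy}).
\end{proof}

In case (a) we also have to treat configurations which are not discrete. As in \cite{KLNS1}, we compare with the nearest corners. Given $A_n\in[-1,1]^d$, let $\sigma(n)\in\cS$ be a nearest corner and $t_n=|A_n-\sigma(n)|_1$. Define $b$, $\cE$ and $Z$ by means of the discrete configuration $\sigma$.

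\begin{lemma}\label{lem:cube}
In case (a), if $\eta$ and then $h$ are small, all periodic $A$ and $f$ satisfy
\begin{equation}\label{eq:cube}
\ft_{A,E_*}(f)\ge c\Big(\int\cE+Z+\sum_nt_n\|f\|_n^2\Big).
\end{equation}
\end{lemma}

\begin{proof}
Apply (iv) with $\tilde A=\sigma$, replace $\alpha_j(p)$ by $\kappa p_j$ using Lemma~\ref{lem:table}, and integrate by parts in each cell. With $C$ depending only on $d$, this gives
\begin{multline*}
\ft_{A,E_*}(f)-\ft_{\sigma,E_*}(f)\ge-2\kappa\sum_n\int_{\Lambda_n}(A_n-\sigma(n))\cdot f\nabla f\\
-(C\eta+o(1))\sum_nt_n\|f\|^2_{H^1(B_n)} .
\end{multline*}
On $\Lambda_n$ we have $-(A_n-\sigma(n))\cdot b=\kappa t_n$. Also $|A_n-\sigma(n)|\le\min(t_n,t_n^{1/2})$. By (\ref{eq:excess}), and up to an error $o(1)t_n\|f\|^2_{H^1(\Lambda_n)}$, the $n$-th term of the first sum is at least
\[
2\kappa^2t_n\|f\|_n^2-2\kappa t_n^{1/2}\|f\|_n\Big(\int_{\Lambda_n}\cE\Big)^{1/2}\ge\frac{\kappa^2}{2}t_n\|f\|_n^2-\frac23\int_{\Lambda_n}\cE .
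\]
We add (\ref{eq:peierls}) and absorb the errors by means of (\ref{eq:block}) and $t_n\le d$.
\end{proof}

We can now finish the proof of Theorem~\ref{thm:cells}. Every periodic discrete configuration has irregular sites. Indeed, if $n$ is regular, then $\sigma_1$ jumps down somewhere on the line $n+\Z e_1$. By periodicity it also jumps up, and this is a defect.

Let $\psi$ be the ground state of a periodic $\omega$ and $f=e^{-\varphi}\psi$. Then $X>0$. By (\ref{eq:hardy}) together with (\ref{eq:peierls}) or (\ref{eq:cube}), we get $E(\omega)>E_*$. Perfect configurations have energy $E_*$, so (\ref{eq:E0}) shows that $E_0=E_*$. Thus no periodic configuration is a minimizer, while the perfect ones are. They are self-trapped in $k$ directions by Lemma~\ref{lem:ground}. All of this holds whenever $\|q-q_h\|_\infty\le h$.

\section{Consequences for the integrated density of states}\label{sec5}

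We now let the $\omega_n$ be independent with distribution $\mu$ and $\supp\mu=K$. Following the sign convention of \cite{BLS2}, the Lifshits exponent is
\[
\gamma=\lim_{\eps\downarrow0}\frac{\log(-\log N(E_0+\eps))}{\log\eps},
\]
so that the classical value is $-d/2$.

\begin{theorem}\label{thm:nolifshits}
Consider the setting of Theorem~\ref{thm:wells} or that of Theorem~\ref{thm:cells}(a).

(a) Let $K=DG$ or $K=[-d_{max},d_{max}]^d$, respectively, and let $\mu$ have a density which is bounded above and away from zero on $K$. Then
\[
-\log N(E_0+\eps)\asymp|\log\eps|^{d+1}.
\]

(b) Let $K$ be finite or $K=\{\pm d_{max}\}^d$, respectively. Then
\[
-\log N(E_0+\eps)\asymp|\log\eps|^{d}.
\]
In all these cases $\gamma=0$.
\end{theorem}

\begin{theorem}\label{thm:exponents}
For the models constructed for Theorem~\ref{thm:cells}(b), and every $\mu$ with support $K$,
\[
-\log N(E_0+\eps)\asymp\eps^{-(d-k)/2}|\log\eps|^k .
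\]
Thus each of the values $\gamma=0,-\frac12,\ldots,-\frac{d-1}2$ is taken on a non-empty open set of single-site potentials in $L^\infty([-r,r]^d)$.
\end{theorem}

In the non-overlapping cases, both theorems refer to the potentials of Lemma~\ref{lem:layers}, with $h$ small and fixed. Constants may now depend on the model.

We use two standard estimates. Let $\lambda_L(\omega)$ be the lowest Dirichlet eigenvalue on a lattice cube of side $L$. Then, see \cite{CL},
\begin{equation}\label{eq:idslow}
N(E)\ge L^{-d}\,\PP(\lambda_L(\omega)<E).
\end{equation}
For the converse let $L=\lceil1/\eps\rceil$, and let $\omega^L$ be the periodic extension of the restriction of $\omega$ to a cube of side $L$. For small $\eps$,
\begin{equation}\label{eq:idsup}
N(E_0+\eps)\le C\,\PP\big(E(\omega^L)\le E_0+2\eps\big).
\end{equation}
To see this, localize by the IMS formula \cite{CFKS} to overlapping cubes of side $L'=2\lfloor L/4\rfloor$. The localization error is $O(L^{-2})<\eps$. Each cube has at most $CL^d$ Dirichlet eigenvalues below $E_0+2\eps$, and none unless $\lambda_{L'}\le E_0+2\eps$. Finally $E(\omega^L)\le\lambda_{L'}(\omega)$ for concentric cubes.

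\vspace{.3cm}

We first \emph{prove the lower bounds on $N$} in both theorems. Let $\omega^*$ be the self-trapped minimizer and $\psi^*$ its ground state, with $k=d$ in Theorem~\ref{thm:nolifshits}. Let $f=\theta\psi^*$, where $\theta$ is a cutoff on the scale $C|\log\eps|$ in the first $k$ variables and on the scale $C\eps^{-1/2}$ in the others. For large $C$,
\[
Q_{\omega^*}(f)-E_0\|f\|^2=\int_{\R^d}|\nabla\theta|^2(\psi^*)^2\le\frac\eps2\|f\|^2 .
\]
The form $Q_\omega(f)$ involves at most $C\eps^{-(d-k)/2}|\log\eps|^k$ displacements. If $K$ is finite, each of them equals $\omega^*_n$ with probability at least $c$, and (\ref{eq:idslow}) gives the claim.

If $\mu$ has a density, we require $|\omega_n-\omega_n^*|\le c\eps$ instead. Moving the translations from $q$ onto $f^2$ shows that
\[
|Q_\omega(f)-Q_{\omega^*}(f)|\le Cc\,\eps\int_{\R^d}|\nabla f^2|<\frac\eps2\|f\|^2
\]
for small $c$, since $\|\nabla f\|\le C\|f\|$. Each of these conditions has probability at least $c'\eps^d$, because $K$ is a convex body. Hence $N(E_0+\eps)\ge\exp(-C|\log\eps|^{d+1})$.

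\vspace{.3cm}

For the upper bounds we use (\ref{eq:idsup}). Let $\omega$ be $L$-periodic with $E(\omega)\le E_0+2\eps$ and normalized ground state $\psi$. Put $R=\lfloor c_0|\log\eps|\rfloor$. We take $c_0$ so small that the factors $e^{CR}$ below, which come from Harnack's inequality, are at most $\eps^{-1/4}$.

We begin with the \emph{setting of Theorem~\ref{thm:wells}}, in the notation of Section~\ref{sec3}. Let $g_0(n)=\max_{a\in K}F(n+a)-F(y_n)$. Optimizing all displacements for $\psi$ cannot push the energy below $E_0$, so $\sum_ng_0(n)\le2\eps$. Call $x\in\Z^d$ {\it good} if $B(x,R)$ meets at most one cluster and $g_0(n)\le\eps^{1/2}\psi(x)^2$ for all $n\in B(x,R)$.

The sum of $\psi(x)^2$ over the sites which violate the second condition is at most $CR^d\eps^{1/2}$. To treat the first, color the clusters in a period independently and with equal probabilities. If $B(x,R)$ meets two clusters, they get different colors with probability $1/2$. In this event $\psi(x)^2\le e^{CR}m(x)^2$, by (\ref{eq:near}) and (\ref{eq:harnack}). Averaging (\ref{eq:repulsion}) shows that these sites contribute at most $Ce^{CR}\eps$. Since $\sum_x\psi(x)^2\ge c$, a good site $x$ exists.

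For all but $C$ of the indices $n\in B(x,R/2)$, the point $y_n$ has distance at least $2\ell$ from all heavy cells. These indices satisfy
\begin{equation}\label{eq:almostopt}
g_0(n)\le\eps^{1/2}e^{CR}F(y_n)\le\eps^{1/4}F(y_n).
\end{equation}
By the last assertion of Lemma~\ref{lem:split}, $\omega_n$ must lie within $2\ell$ of $\partial(DG)$. This has probability $p<1$, since $K$ meets $B(0,d)$.

If $K=DG$ we can say more. We have $\Delta\psi^2\ge\kappa^2\psi^2/2$ on $B(y_n,r+1)$, so $\Delta F\ge cF(y_n)$ on $B(y_n,1)$. Taking spherical means gives $g_0(n)\ge cs^2F(y_n)$, where $s=\min(1,\dist(\omega_n,\partial K))$. By (\ref{eq:almostopt}), $s\le C\eps^{1/8}$. For a bounded density this has probability $p\le C\eps^{1/8}$.

Summing over $x$ and over the exceptional indices, we bound the probability in (\ref{eq:idsup}) by $L^dR^Cp^{cR^d}$. As $d\ge2$, the prefactor is negligible, and we obtain both upper bounds.

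\vspace{.3cm}

Next consider \emph{Theorem~\ref{thm:cells}(a) with a density}. With $f=e^{-\varphi}\psi$, Lemma~\ref{lem:cube} gives $\sum_nt_n\|f\|_n^2\le C\eps$. If every site were within distance $R$ of a site with $t_n>\eps^{1/2}$, Harnack's inequality would give $\|f\|^2\le Ce^{CR}\eps^{1/2}$, which is false for small $\eps$. So $t_n\le\eps^{1/2}$ throughout some ball of radius $R$. This has probability at most $L^d(C\eps^{d/2})^{cR^d}$, as required.

\vspace{.3cm}

It remains to treat \emph{$K=hT\cS$}, which covers Theorem~\ref{thm:exponents} and the last case of Theorem~\ref{thm:nolifshits}(b). Put $\Phi(n)=\|f\|_n$, with $f$ as above. By Lemma~\ref{lem:peierls}, $\int\cE+X\le C\eps$.

Let $i>k$. If $n$ and $n+e_i$ are both regular, they belong to the same function $u$, which is periodic in $x_i$. Writing $f=ug$, we have $u\nabla g=\nabla f-\beta_nf$, and so
\[
|\Phi(n+e_i)-\Phi(n)|^2\le\|u\,(g(\cdot+e_i)-g)\|_n^2\le C\int_{\Lambda_n\cup\Lambda_{n+e_i}}\cE .
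\]
If one of the two sites is irregular, both cells are counted in $X$.

Call $n$ {\it exposed} if there is a defect between two cells of the slice $n+(\{-R,\ldots,R\}^k\times\{0\}^{d-k})$. An exposed site is within distance $CR$ of an irregular one. Altogether,
\begin{equation}\label{eq:discrete}
\sum_n\sum_{i>k}|\Phi(n+e_i)-\Phi(n)|^2\le C\eps,\qquad\sum_{n\ \mathrm{exposed}}\Phi(n)^2\le Ce^{CR}\eps .
\end{equation}
Let $l=\lfloor c_1\eps^{-1/2}\rfloor$, and consider the lattice translates $\Pi$ of $\{0\}^k\times\{1,\ldots,l\}^{d-k}$. For $k=d$ these are single sites. If at least half of the sites of $\Pi$ are exposed, the discrete Poincar\'e inequality gives
\[
\sum_{n\in\Pi}\Phi(n)^2\le Cl^2\sum_{n\in\Pi}\sum_{i>k}|\Phi(n+e_i)-\Phi(n)|^2+C\sum_{n\in\Pi\ \mathrm{exposed}}\Phi(n)^2 .
\]
If this were the case for all $\Pi$, averaging over $\Pi$ and using (\ref{eq:discrete}) would give $\|f\|^2\le Cc_1^2+C\eps^{3/4}$. For small $c_1$ this is false. Hence more than half of the sites of some $\Pi$ are not exposed.

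The slices through different sites of $\Pi$ are disjoint. Each contains $cR^k$ disjoint pairs of adjacent cells, and each pair forms a defect with a fixed positive probability. So the sites of $\Pi$ fail to be exposed independently, each with probability at most $e^{-cR^k}$. The probability in (\ref{eq:idsup}) is therefore at most
\[
L^d\big(2e^{-cR^k/2}\big)^{l^{d-k}}\le\exp\big(-c'\eps^{-(d-k)/2}|\log\eps|^k\big).
\]
This completes the proof of both theorems.

\section{Concluding remarks}\label{sec6}

Our results leave several questions open.

(i) For a symmetric well supported in $[-r,r]^d$, $r<1/2$, and $K=[-D,D]^d$, there is a periodic minimizer at $D=1/2-r$ and none for large $D$. We do not know where the change occurs, or whether it occurs only once. We also have no result for repulsive potentials with large displacements, where the gain (\ref{eq:growth}) is absent.

(ii) The potentials in Theorem~\ref{thm:cells} are large and change sign, and $r$ is close to $1/2$. It would be interesting to find self-trapping without overlap for sign-definite $q$, or in the range $r<1/4$ used in \cite{BLS2,KLNS1}. Our examples do not contradict the conjecture of \cite{KN2,KLNS1} that $\gamma=-d/2$ for symmetric $q$ under (\ref{eq:corners}).

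(iii) We have determined the order of $\log N$, but not the leading constant. This would require the asymptotic shape of the level sets of the self-trapped ground state. We also do not know whether a finitely supported $\mu$ can give a Lifshits exponent which is not a multiple of $1/2$.

(iv) In all our models the IDS vanishes faster than any power at $E_0$. The failure of the Lifshits law is thus no evidence against localization near $E_0$, a question which we have not addressed.

\bigskip
\end{document}
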